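\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\M}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}
\newcommand{\UU}{\mathbb U}
\newcommand{\sH}{\mathsf H}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Spec}{Spec}
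\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The three-step solvable section conjecture for non-isotrivial curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q$ be finitely generated, and let $X/K$ be a smooth
proper curve of genus at least two that cannot be defined over
$\overline\Q$. For every prime $\ell$ and every $m\geq2$, we
determine all section classes of the geometrically $m$-step
solvable pro-$\ell$ fundamental group of $X$.
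For $m\geq3$ they are exactly the rational points.
For $m=2$ they are the rational divisors of degree one with
$\Zl$-coefficients that are supported on a single
prime-to-$\ell$ torsion packet; in particular, three steps
cannot be replaced by two.
On the generic pointed curve of genus at least three, the
metabelian quotient already has only the tautological sections.
The geometrically pro-$\ell$ and full profinite section
conjectures for $X$ follow.
The proof shows, by a differential argument in the manner of
Manin and Buium, that the tower attached to a section has
perfectoid residue fields away from a divisor. This allows us
to compute all universal norms in the tower.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We classify the sections of the geometrically $m$-step solvable
pro-$\ell$ fundamental group of a non-isotrivial curve over a
field finitely generated over $\Q$. From derived length three
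onward, every section comes from a unique rational point.
In derived length two further sections can occur, and we
describe all of them.

Grothendieck conjectured that, for a proper hyperbolic curve
over such a field, the rational points correspond bijectively
to the conjugacy classes of splittings of the arithmetic
fundamental group. Luo and Watanabe \cite{LW} proved this for
the generic $n$-pointed curve of genus $g$, where $g\geq3$ and
$n\geq1$. They also showed that the geometric fundamental group
may be replaced by its maximal pro-$\ell$ quotient. This
suggests two questions: how special may the curve be, and how
much of the geometric group is needed?

Let $K/\Q$ be finitely generated, and let $X/K$ be a smooth
proper geometrically connected curve of genus $g\geq2$.
We call $X$ \emph{non-isotrivial} if $X_{\bar K}$ has no model
over $\overline\Q$. Fix a prime $\ell$, put
$\Delta=\pi_1(X_{\bar K})$, and let $N$ be its maximal pro-$\ell$
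quotient. Let $N_m$ be the maximal quotient of $N$ of derived
length at most $m$. Thus $N_1$ is the Tate module of the
Jacobian and $N_2$ is metabelian. For $Q$ equal to $\Delta$,
$N$ or $N_m$, denote by $\Sec_K(Q)$ the set of
$Q$-conjugacy classes of continuous sections of
\[
 1\longrightarrow Q\longrightarrow
 \pi_1(X)/\ker(\Delta\to Q)\longrightarrow G_K\longrightarrow1.
\]
Two points of $X(\bar K)$ lie in the same \emph{$\ell'$-packet}
if their difference has finite order prime to $\ell$ in the
Jacobian.

\begin{theorem*}[Main theorem]
Let $X/K$ be non-isotrivial of genus $g\geq2$, and let $\ell$
be any prime.
\begin{enumerate}[label=\textup{(\roman*)}]
\item
For every $m\geq3$, all the maps
\[
 X(K)\longrightarrow\Sec_K(\Delta)\longrightarrow\Sec_K(N)
 \longrightarrow\Sec_K(N_m)
\]
are bijective.
\item
The map $X(K)\to\Sec_K(N_2)$ extends to a natural bijection
\[
 \left\{\begin{array}{c}
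 \text{$G_K$-invariant finite sums }\sum a_y[y],\
 a_y\in\Zl,\ \sum a_y=1,\\
 \text{supported on a single $\ell'$-packet of }X(\bar K)
 \end{array}\right\}
 \xrightarrow{\ \sim\ }\Sec_K(N_2).
\]
\item
Let $k/\Q$ be finitely generated, $g\geq3$, $n\geq0$, and let
$X$ be the generic fiber of the universal complete curve over
$\M_{g,n/k}$. For every $m\geq2$, the only section classes with
kernel $N_m$, over the stack or over its function field, are
the $n$ tautological ones, and these are distinct.
\end{enumerate}
\end{theorem*}

Part (i) is Theorem~\ref{thm:solvable} together with
Corollary~\ref{cor:profinite}, part (ii) is
Theorem~\ref{thm:metabelian}, and part (iii) is
Corollary~\ref{cor:generic}. The sections are not assumed to
lift to any larger quotient. The bound $m\geq3$ in (i) is sharp
for every $g$ and $\ell$, and the bound $m\geq2$ in (iii) is
sharp for $n\geq1$; see Remark~\ref{rem:sharp}.

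The closest earlier result is the theorem of Luo and Watanabe.
It concerns the kernels $\Delta$ and $N$ for generic pointed
curves, and builds on Hain's work on their rational points and
unipotent sections \cite{Hain}. We recover it, using Hain's
count of the rational points. For general curves, Sa\"idi
\cite{Saidi16} and Bresciani \cite{Bresciani} reduced the
profinite conjecture to number fields, assuming respectively a
finiteness conjecture for Shafarevich--Tate groups and the weak
Bombieri--Lang conjecture; for certain classes of curves their
reductions are unconditional. The preprint \cite{OpenAI} on the
$p$-adic section conjecture gives examples over number fields,
and \cite{Powers} treats some constant curves over function
fields. We use neither of these.

Solvable quotients have mostly been studied for homomorphisms
between fundamental groups of curves. Mochizuki
\cite[Thm.~18.1]{Mochizuki} obtains metabelian conclusions from
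five-step solvable data, and Yamaguchi \cite{Yamaguchi}
reconstructs curves from their metabelian groups. For sections,
Sa\"idi \cite{Saidi23} found nongeometric metabelian examples
over $p$-adic fields. Hoshi \cite{Hoshi} found nongeometric
pro-$\ell$ examples over number fields, so non-isotriviality
cannot be omitted from (i). We do not settle the profinite
conjecture for isotrivial curves, which by
\cite[Thm.~C]{Saidi16} is a problem over number fields.
Nor do we extend Hain's unipotent theorem to all non-isotrivial
curves.

The proof begins by making the problem linear. A section $s$
with kernel $N_m$ defines a tower of \'etale covers $X_i\to X$.
Its lifts to $N_{m+1}$ are the norm-compatible systems of
degree-one classes in a variant of $H^2(X_i,\Zl(1))$.
Our central result, Theorem~\ref{thm:norms}, says that every
norm-compatible system is the class of a unique
$\Zl$-divisor on $\varprojlim X_i$.

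To prove this, we spread $X$ out to a surface. The $\ell$-adic
Riemann--Hilbert correspondence \cite{LZ,DLLZ} attaches an
algebraic connection to the abelian part of $s$. A point of the
tower whose residue field is not perfectoid produces a
horizontal vector for this connection. By an argument going
back to Manin and Buium \cite{Manin,Buium}, such vectors occur
only over a divisor. Off this divisor, coherent cohomology
approximates all of $H^2_c$, and Tate classes annihilate coherent
cohomology. The criterion for perfectoidness is He's \cite{He},
and the comparison with the cohomology of a topological space
follows Scholze \cite{ScholzeTorsion} and He. The abelian tower
of a single curve was shown to be perfectoid in \cite{Covers}.
The link between deep ramification and universal norms is due
to Coates and Greenberg \cite{CG}.

Section~\ref{sec:conventions} expresses lifts of sections as
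universal norms, and Section~\ref{sec:descent} spreads them out.
Section~\ref{sec:connection} studies the connection,
Section~\ref{sec:perfectoid} the residue fields, and
Section~\ref{sec:norms} the universal norms. The main theorem
is deduced in Section~\ref{sec:main}.

\section{Fundamental groups and section conventions}
\label{sec:conventions}

We recall the cycle class of a section \cite{Mochizuki,EW} and
its tower of neighborhoods \cite{Tamagawa,Stix}, in the form
needed for solvable kernels.

\subsection{Solvable kernels}

Let $B$ be the spectrum of a field of characteristic zero, or a
smooth connected affine curve over such a field. A \emph{curve
over $B$} is a smooth proper morphism $f:Y\to B$ whose geometric
fibers are connected curves of genus at least two. Then
$\pi_1(Y)$ is an extension of $\pi_1(B)$ by the fundamental group
$\Delta$ of a geometric fiber. Put $R_0=\Delta$, and let
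$R_{m+1}$ be the kernel of the maximal abelian pro-$\ell$
quotient of $R_m$. Then $N_m=\Delta/R_m$ and
$N=\varprojlim N_m$. A \emph{section with kernel $N_m$} is a
continuous section of $\pi_1(Y)/R_m\to\pi_1(B)$, and
$\Sec_B(N_m)$ is the set of their $N_m$-conjugacy classes.
We write $s_y$ for a section induced by $y\in Y(B)$.

\begin{lemma}\label{lem:limit}
For an inverse sequence of profinite extensions of a fixed
profinite group, the set of section classes of the limit is
the limit of the sets of section classes.
\end{lemma}

\begin{proof}
The representatives of a class form an orbit of the profinite
kernel, hence a nonempty compact set. A compatible system of
classes therefore has a compatible system of representatives.
If two sections of the limit are conjugate at every level,
the sets of conjugators are nonempty and compact, so their
limit is nonempty.
\end{proof}

\subsection{Abelian sections and cycle classes}

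For a curve $f:Y\to B$ with Jacobian $J$, put
\[
 \sH(Y/B)=\varprojlim_n
 H^2\bigl(B,\tau_{\geq1}Rf_*\Z/\ell^n(1)\bigr).
\]
There is an exact sequence
\begin{equation}\label{eq:degree}
 0\longrightarrow H^1(B,T_\ell J)\longrightarrow\sH(Y/B)
 \xrightarrow{\deg}\Zl.
\end{equation}
A divisor $D$ on $Y$ with $\Zl$-coefficients has a class
$\cl(D)\in\sH(Y/B)$. For an ordinary divisor of degree zero this
is, up to sign, its Kummer class. A finite \'etale map of curves
induces a norm map on $\sH$. It preserves degrees and is
compatible with pushforward of divisors.

\begin{lemma}\label{lem:abelian}
The set $\Sec_B(N_1)$ is in bijection with the set of elements
of degree one in $\sH(Y/B)$. The bijection sends $[s_y]$ to
$\cl(y)$, and commutes with base change and with pushforward
along finite \'etale maps of curves.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:limit} we may work with coefficients
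$A=\Z/\ell^n$. Relative Poincar\'e duality gives
\[
 H^2(B,\tau_{\geq1}Rf_*A(1))=\Hom(\tau_{\leq1}Rf_*A,A).
\]
The elements of degree one are the retractions $r$ of the first
arrow in the triangle
\[
 A\longrightarrow\tau_{\leq1}Rf_*A\longrightarrow R^1f_*A[-1].
\]
They correspond bijectively to the right inverses $z$ of the
second arrow, by the condition $r\circ z=0$. Such a right inverse
is a class in $H^1(\pi_1(Y),N_1/\ell^n)$ whose restriction to
$\Delta$ is the quotient map. The zero set of a representing
cocycle is the inverse image in $\pi_1(Y)$ of a section with
kernel $N_1/\ell^n$. Every section arises from a unique cocycle
in this way, and adding a coboundary conjugates the section.

For $y\in Y(B)$, the retraction attached to $\cl(y)$ is $y^*$.
Hence $y^*z=0$, and the section is $s_y$. For a finite \'etale map
$\pi:Y'\to Y$, the norm of $r'$ is $r=r'\circ\pi^*$. Then $r'$
kills $\pi^*z$, so $\pi^*z$ is the image of $z'$ under the map of
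coefficient groups. Thus $\pi$ carries the section of $z'$ to
that of $z$. Compatibility with base change is clear.
\end{proof}

\subsection{The tower of a section}

Let $s$ be a section with kernel $N_m$, where $m\geq0$. Choose open
characteristic subgroups $N_m=Q_0\supseteq Q_1\supseteq\cdots$
with trivial intersection. The subgroups $Q_i\cdot s(\pi_1(B))$
define finite \'etale covers $Y_i\to Y$, with $Y_0=Y$, and each
$Y_i$ is a curve over $B$. We call $(Y_i)$ the \emph{tower} of $s$,
and
\[
 \sH_\infty(s)=\varprojlim_i\sH(Y_i/B)
\]
its group of \emph{universal norms}.

\begin{lemma}\label{lem:lifts}
The lifts of $s$ to sections with kernel $N_{m+1}$, modulo
conjugation by $R_m/R_{m+1}$, correspond bijectively to the
elements of degree one in $\sH_\infty(s)$. For a compatible
system of points $y_i\in Y_i(B)$, the element $(\cl(y_i))$
corresponds to a section induced by $y_0$.
\end{lemma}

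\begin{proof}
The geometric fundamental groups of the $Y_i$ have intersection
$R_m$. Writing $J_i$ for the Jacobian of $Y_i$, we get
\begin{equation}\label{eq:layer}
 R_m/R_{m+1}=\varprojlim_i T_\ell J_i.
\end{equation}
Hence the inverse image of $s(\pi_1(B))$ in $\pi_1(Y)/R_{m+1}$ is
the limit of the geometrically abelian pro-$\ell$ quotients of the
$\pi_1(Y_i)$. Its sections are the lifts of $s$. Now apply
Lemmas~\ref{lem:limit} and~\ref{lem:abelian}.
\end{proof}

Return to $X/K$. For a section $s$ with kernel $N_m$ and tower
$(X_i)$, put $\widetilde X=\varprojlim X_i$ and
\[
 \Sigma(s)=\{y\in X(\bar K):
 [s_y]=[s]\text{ in }\Sec_{K'}(N_m)
 \text{ for some finite }K'/K(y)\}.
\]

\begin{lemma}\label{lem:finite-orbits}
The fiber of $\Sec_K(N_{m+1})\to\Sec_K(N_m)$ over $[s]$ is the set
of elements of degree one in $\sH_\infty(s)$. The points of
$\widetilde X(\bar K)$ with finite $G_K$-orbit map bijectively
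onto $\Sigma(s)$.
\end{lemma}

\begin{proof}
By the Mordell--Weil--N\'eron theorem, an open subgroup
$G'\subseteq G_K$ fixes no nonzero vector in the Tate module of
an abelian variety over $K$. Apply this to \eqref{eq:layer} for
each truncation of $s$. It follows, layer by layer, that the
centralizer of $s(G')$ in $N_m$ is trivial. Thus an element of
$N_{m+1}$ that conjugates one lift of $s$ to another lies in
$R_m/R_{m+1}$, and Lemma~\ref{lem:lifts} gives the first assertion.

The fiber of $\widetilde X$ over $y\in X(\bar K)$ is $N_m$, on
which $G_{K(y)}$ acts by
\begin{equation}\label{eq:fiber-action}
 \sigma\cdot v=s_y(\sigma)\,v\,s(\sigma)^{-1}.
\end{equation}
There is a point with finite orbit exactly when $y\in\Sigma(s)$.
If $G'$ fixes $v$ and $v'$, then $v^{-1}v'$ centralizes $s(G')$,
so $v=v'$.
\end{proof}

Let $\Zl[\Sigma(s)]$ be the free $\Zl$-module on $\Sigma(s)$.
By the lemma, a $G_K$-invariant element lifts canonically to
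$\widetilde X$, and so defines compatible $\Zl$-divisors on the
$X_i$. We obtain a degree-preserving homomorphism
\begin{equation}\label{eq:class-map}
 \cl:\Zl[\Sigma(s)]^{G_K}\longrightarrow\sH_\infty(s).
\end{equation}

\section{Descent from the generic point}
\label{sec:descent}

From now on $X$ is non-isotrivial. Its \emph{field of moduli} is
the residue field of its image in the coarse moduli space over
$\Q$. This subfield of $K$ contains a transcendental element $t$.
Extend $t$ to a transcendence basis $t,t_2,\ldots,t_d$ of $K/\Q$,
and let $k_0$ be the algebraic closure of $\Q(t_2,\ldots,t_d)$
in $K$. Choose a smooth affine geometrically connected curve
$S/k_0$ with function field $K$, over which $X$ extends to a curve
\[
 f:\cX\longrightarrow S.
\]
The next lemma is the usual weight argument for specializing
sections; compare \cite[Ch.~8]{Stix} and \cite[Sec.~7]{LW}.

\begin{lemma}\label{lem:descent}
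\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item
For any curve $Y\to B$, restriction of $\sH(Y/B)$ to the generic
point of $B$ is injective. It is bijective when $B=S$.
\item
Every section of $X/K$ with kernel $N_m$ comes from a section of
$\cX/S$. Its tower extends to finite \'etale covers
$\cX_i\to\cX$, and $\sH(X_i/K)=\sH(\cX_i/S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\dim B=1$, and let $b\in B$ be closed. By purity, the
cohomology of $\tau_{\geq1}Rf_*\Z/\ell^n(1)$ with support in $b$
vanishes in degree two and equals $H^0(b,J[\ell^n](-1))$ in degree
three. The localization sequence shows that restriction is
injective, and that its cokernel embeds in
$\prod_bH^0(b,T_\ell J(-1))$. If $B=S$, the residue fields are
finitely generated and $T_\ell J(-1)$ is pure of weight one, so
this product is zero.

For (ii), use induction on $m$, the case $m=0$ being trivial.
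If a section with kernel $N_m$ extends over $S$, so does its
tower. By (i) and Lemma~\ref{lem:lifts}, so do its lifts to
$N_{m+1}$.
\end{proof}

Until the end of Section~\ref{sec:norms}, fix a section $s$ with
kernel $N_m$, where $m\geq1$, and put
$\widetilde\cX=\varprojlim\cX_i$. Since $\Ql$ has infinite
transcendence degree over $\Q$, we may embed $k_0$ in a finite
extension $F$ of $\Ql$. Enlarge $F$ so that there is a point
$a\in\cX(F)$, and let $C$ be the completion of $\bar F$.

\section{The connection attached to a section}
\label{sec:connection}

Only the image of $s$ in $\Sec_K(N_1)$ is used in this section.
We attach to it a differential equation, and show that its
solutions lie over a divisor.

\subsection{A de Rham extension}

We use two facts about $\ell$-adic local systems on a smooth
connected $F$-variety. A local system that is de Rham at one
closed point is de Rham, and its filtered connection $D_\dR$
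commutes with pullback \cite[Thm.~3.9]{LZ}. Moreover, $D_\dR$ is
the analytification of a tensor functor to \emph{algebraic}
filtered bundles with integrable connection, and geometric
\'etale cohomology has the same dimension as the corresponding
de Rham cohomology \cite[Thm.~1.1]{DLLZ}.

Let $\VV$ be the pullback to $\cX_F$ of the rational Tate module
of the Jacobian of $\cX/S$. The modification in the following
proof is in the spirit of \cite{Petrov}.

\begin{lemma}\label{lem:de-rham}
There is an extension of de Rham local systems
$0\to\VV\to\EE\to\Ql\to0$ on $\cX_F$ that splits over
$\widetilde\cX_C$, and such that $H^0(\cX_{\bar b},\EE^\vee)$ is
one-dimensional for every geometric point $\bar b$ of $S_F$.
\end{lemma}

\begin{proof}
Use the point $a$ to write $\pi_1(\cX_F)=\Pi\rtimes G_F$, and let
$V$ be the stalk of $\VV$. As in Lemma~\ref{lem:abelian}, $s$ gives
a cocycle $z:\pi_1(\cX_F)\to V$. It vanishes on the fundamental
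group of the tower and maps $\Delta$ onto a lattice. Put
$\bar z=z|_\Pi$.

The $\Pi$-module $V$ is semisimple \cite[Thm.~4.2.6]{Deligne}.
Hence $V=V^\Pi\oplus V'$, and both summands are stable under
$\pi_1(\cX_F)$. Subtract from $z$ the inflation of the
$V^\Pi$-component of $z|_{G_F}$. This does not change $\bar z$, and
now $z(G_F)\subseteq V'$. Let $\EE$ correspond to $V\oplus\Ql e$
with $\gamma e=e+z(\gamma)$. The splitting and the assertion about
$H^0$ follow from the two properties of $\bar z$.

It remains to check that $\EE$ is de Rham at $a$. Let $Z^1$ be the
space of continuous cocycles $\Pi\to V$, and let $d:V\to Z^1$ be
the coboundary. The cocycle identity gives
$\sigma\bar z-\bar z=d(z(\sigma))$ for $\sigma\in G_F$. Writing
$v^0$ for the $V^\Pi$-component of $v$, we obtain a
$G_F$-equivariant injection
\[
 V\oplus\Ql e\longrightarrow Z^1\oplus\Ql\oplus V^\Pi,\qquad
 v+\lambda e\longmapsto(dv+\lambda\bar z,\lambda,v^0).
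\]
So it suffices to show that $Z^1=H^1(\cX_{\bar F},a;\VV)$ is
de Rham. Put $Y=(\cX\times_S\cX)_F$, and let $Y_a$ be the fiber of
the first projection over $a$. This projection has a section.
By the Leray spectral sequence, $Z^1$ is therefore a subquotient of
$H^2(Y_{\bar F},Y_{a,\bar F};\Ql(1))$. The latter group is a direct
summand in the cohomology of two copies of $Y$ glued along $Y_a$.
The \'etale cohomology of any separated $F$-scheme of finite type
is de Rham \cite{Kisin}.
\end{proof}

Put $\cE=D_\dR(\EE)$. By compatibility with pullback and GAGA for
the proper map $f$, it is an extension of algebraic filtered
connections
\[
 0\longrightarrow f^*\cH\longrightarrow\cE
 \longrightarrow\cO\longrightarrow0,
\]
where $\cH$ has rank $2g$ on $S_F$. Looking at closed points, we see
that $\Fil^{-1}\cE=\cE$ and $\Fil^1\cE=0$, that $\cW=\Fil^0\cH$ has
rank $g$, and that $\Fil^0\cE\to\cO$ is surjective.

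Let $P\to\cX_F$ be the $f^*\cW$-torsor of lifts of $1$ to
$\Fil^0\cE$, and let $e_P$ be the tautological lift. Put
\[
 \vartheta=\nabla e_P\in H^0(P,\cH\otimes\Omega^1_{P/F}).
\]
Integrability gives $\nabla\vartheta=0$. For a local section $h$ of
$\cH^\vee$, let $\vartheta_h$ be the image of
$\langle h,\vartheta\rangle$ in $\Omega^1_{P/S_F}$.

\begin{lemma}\label{lem:span}
The map $h\mapsto\vartheta_h$ identifies $\cW^\perp$ with
$f_*\Omega^1_{\cX_F/S_F}$. The forms $\vartheta_h$ with
$h\in\cH^\vee$ generate $\Omega^1_{P/S_F}$.
\end{lemma}

\begin{proof}
Locally $e_P=e_0+w$, where $e_0$ is a lift of $1$ on $\cX_F$ and $w$
is the fiber coordinate, with values in $\cW$. The relative
derivative of $w$ has values in $\cW$. Thus $\vartheta_h$ comes from
$\cX_F$ when $h\in\cW^\perp$, and in general its restriction to a
fiber of $P\to\cX_F$ is the constant form $h|_\cW$.

Let $b\in S_F$ be closed, and suppose that $h\in\cW_b^\perp$ has
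$\vartheta_h=0$. Extend $h$ to the linear form on $\cE|_{\cX_b}$ that
vanishes on $\Fil^0$. This form is horizontal. By
Lemma~\ref{lem:de-rham} and the comparison of dimensions, every
horizontal form is a multiple of the projection to $\cO$. Hence
$h=0$. So $\cW^\perp\to f_*\Omega^1_{\cX_F/S_F}$ is a fiberwise
injective map between bundles of rank $g$, which proves the first
assertion. The second follows because the canonical system of a
curve has no base points.
\end{proof}

\subsection{Horizontal points}

Let $L/F$ be a field with an $F$-derivation $\partial$, and let
$q\in P(L)$. Composing $q^*$ with $\partial$ gives a tangent vector
$\partial q$ at $q$. We call $q$ \emph{horizontal} if
$\partial q\neq0$ and $\vartheta(\partial q)=0$.

\begin{lemma}\label{lem:dominated}
Let $\UU_0\subseteq\UU$ be algebraically closed fields of
characteristic zero. If a smooth proper curve of genus at least two
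over $\UU$ is dominated by a variety defined over $\UU_0$, then it
has a model over $\UU_0$.
\end{lemma}

\begin{proof}
We may take the variety $Y/\UU_0$ to be smooth and projective. The
rational map from $Y_\UU$ is then a morphism. Embed the curve in its
Jacobian $J$ using the image of a point of $Y(\UU_0)$. The kernel of
the surjection $\operatorname{Alb}(Y)_\UU\to J$ is the closure of its
torsion points, so it is defined over $\UU_0$. Hence $J$, the map
$Y_\UU\to J$, and its image are defined over $\UU_0$.
\end{proof}

The next proposition is a form of the finiteness theorem of Manin
and Buium \cite{Manin,Buium}. The proof by invariant forms is close
to the method of \cite{PZ}.

\begin{proposition}\label{prop:horizontal}
There is a finite set of closed points of $X_{F(S)}$ whose closure
$\cZ\subset\cX_F$ contains the image of every horizontal point, for
every $(L,\partial)$.
\end{proposition}

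\begin{proof}
Let $q$ be horizontal. By Lemma~\ref{lem:span}, the image of
$\partial q$ in the tangent space of $S_F$ is nonzero. Since
$\partial$ kills elements algebraic over $F$, the point $q$ lies over
the generic point of $S_F$, and $\partial t\neq0$. After rescaling,
$\partial$ extends the derivation $d/dt$ of $F(S)$.

Let $V$ be an irreducible component of the Zariski closure of the
horizontal points in $P_{F(S)}$. We must show that $V$ does not
dominate $X_{F(S)}$. On the smooth locus of $V$, the form $\vartheta$
embeds $T_{V/F(S)}$ as a subbundle of $\cH\otimes\cO_V$. Applying
$\vartheta$ to local lifts of $d/dt$ gives a well-defined section of
the quotient bundle. This section vanishes at the horizontal points,
so it is zero. Thus $d/dt$ extends to a derivation $v$ of the
function field of $V$ with $\vartheta(v)=0$. As $\nabla\vartheta=0$,
Cartan's formula gives
\begin{equation}\label{eq:cartan}
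 (\nabla_{d/dt}\otimes1+1\otimes\mathcal L_v)\,\vartheta=0,
\end{equation}
where $\mathcal L_v$ is the Lie derivative.

Choose an algebraically closed differential extension $\UU$ of
$(F(S),d/dt)$ over which $\cH^\vee$ has a horizontal basis
$h_1,\ldots,h_{2g}$. Let $\UU_0$ be its field of constants, and let
$M$ be the function field of a component of $V_\UU$. The derivation
$v$ and that of $\UU$ extend to a derivation of $M$, again denoted
$v$. Put $M_0=\ker v$ and $M_1=M_0\UU$.

By \eqref{eq:cartan}, the forms
$\alpha_j=\vartheta_{h_j}\in\Omega^1_{M/\UU}$ are killed by
$\mathcal L_v$. By Lemma~\ref{lem:span}, we may number them so that
$\alpha_1,\ldots,\alpha_r$ is a basis. The coefficients in this basis
of a form killed by $\mathcal L_v$ lie in $M_0$. This applies to every
$\alpha_j$, and to $db$ for $b\in M_0$. Therefore
\[
 A=M_1\alpha_1\oplus\cdots\oplus M_1\alpha_r
\]
contains $dM_1$ and every $\vartheta_h$ with $h\in\cH^\vee\otimes\UU$.

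Suppose that $V$ dominates $X_{F(S)}$, so that $\UU(X)\subseteq M$.
Then $A$ contains the regular differentials of $X_\UU$, by
Lemma~\ref{lem:span}. If two nonzero elements of $A$ are proportional
over $M$, their ratio lies in $M_1$. Hence $M_1$ contains each ratio
$u=\omega'/\omega$ of regular differentials, and also $du/\omega$.
These functions generate $\UU(X)$. Indeed, the ratios suffice unless
$X$ is hyperelliptic, and on $y^2=h(u)$ we have $y=du/\omega$ for
$\omega=du/y$. So $\UU(X)\subseteq M_0\UU$.

The constants $M_0$ are linearly disjoint from $\UU$ over $\UU_0$.
Thus $X_\UU$ is dominated by a variety over $\UU_0$, and has a model
over $\UU_0$ by Lemma~\ref{lem:dominated}. Since $t$ lies in the field
of moduli, we get $t\in\UU_0$. This contradicts $v(t)=1$.
\end{proof}

\section{Perfectoid residue fields}
\label{sec:perfectoid}

We show that the tower has perfectoid completed residue fields away
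from $\cZ$. All valuations in this section have rank one and extend
the valuation of $C$.

\subsection{A criterion for perfectoidness}

Let $L/C$ be a complete valued field, and let $C_L$ be its completed
algebraic closure. The square-zero extension of $F$-algebras
\[
 0\longrightarrow C_L(1)\longrightarrow B_\dR^+(C_L)/\Fil^2
 \longrightarrow C_L\longrightarrow0
\]
gives a connecting map
\[
 \delta:L\longrightarrow H^1(G_L,C_L(1)).
\]
It is an $F$-derivation with values in an $L$-vector space. For
$b\neq0$, choose compatible $\ell^n$th roots $b_n$ of $b$. They give a
Teichm\"uller lift $[b^\flat]$ and a Kummer homomorphism
$\kappa_b:G_L\to\Zl(1)$. Computing with this lift shows that
$\delta(b)$ is the class of $b\,\kappa_b$.

The next two statements are a version of He's criterion
\cite[Thm.~1.8]{He}. We follow the steps of his proof, with a matrix
identity in place of the estimate for differents.

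\begin{lemma}\label{lem:trace}
Let $\partial$ be a derivation of $L$ preserving $\cO_L$. If
$\partial b\neq0$, then $\delta(b)\neq0$.
\end{lemma}

\begin{proof}
We may assume $b\in\cO_L$. Put $L_n=L(b_n)$ and extend $\partial$ to
$\bar L$. For $c\in\cO_{L_n}$, the $\cO_L$-module $\cO_L[c,b_n]$ is
finite and torsion-free, hence free, and it spans $L_n$. Let $A$ and
$B$ be the matrices of $c$ and $b_n$ in a basis. We claim that
\[
 \Tr_{L_n/L}(c\,\partial b_n)=\operatorname{tr}(A\,\partial B)\in\cO_L.
\]
To see this, write $A=QA'Q^{-1}$ and $B=QB'Q^{-1}$ over $\bar L$, with
$A'$ and $B'$ diagonal. Then
$Q^{-1}(\partial B)Q=\partial B'+[Q^{-1}\partial Q,B']$, and the
commutator has zero diagonal. The claim follows because $\partial$
commutes with $G_L$.

Now $\partial b_n=\ell^{-n}b_n\,\partial b/b$ and $b\in b_n\cO_{L_n}$.
Also $[L_n:L]$ divides $\ell^n$. It follows that the normalized trace
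$[L_n:L]^{-1}\Tr_{L_n/L}$ maps $\cO_{L_n}$ into
$(\partial b)^{-1}\cO_L$. These traces therefore extend to a
$G_L$-invariant $L$-linear retraction $\tau:\widehat L_\infty\to L$,
where $L_\infty=\bigcup L_n$.

Suppose $\delta(b)=0$. After trivializing $\Zl(1)$, we have
$\kappa_b(\sigma)=\sigma w-w$ for some $w\in C_L$. By the
Ax--Sen--Tate theorem, $w\in\widehat L_\infty$. Applying $\tau$ gives
$\kappa_b=0$, so every $b_n$ lies in $\cO_L$. This is impossible,
since $|\partial b_n|\to\infty$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $L_0$ be a valued field that is algebraic over a subfield
$C(c_1,\ldots,c_r)$, and let $L$ be its completion. If
$\delta(c_j)=0$ for all $j$, then $L$ is perfectoid.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the image of $\Omega_{\cO_{L_0}/\cO_C}$ in the
finite-dimensional space $\Omega_{L_0/C}$. Suppose that $\Lambda$ is
not the whole space. Its gauge is then a nonzero seminorm, whose
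separated completion is a nonzero finite-dimensional normed space over
$L$. A linear form on it gives a nonzero bounded $C$-derivation
$L_0\to L$. After scaling, this extends to a derivation of $L$
preserving $\cO_L$. It is nonzero on some $c_j$, contrary to
Lemma~\ref{lem:trace}. Hence $\Lambda=\Omega_{L_0/C}$.

Extend the valuation to $\bar L_0$, with valuation ring $\bar\cO$.
Since $C$ is algebraically closed, $\Omega_{\bar\cO/\cO_C}$ is
torsion-free \cite[Thm.~6.5.20]{GR}. So it embeds in
$\Omega_{\bar L_0/C}=\bar\cO\Lambda$, and therefore
$\Omega_{\bar\cO/\cO_{L_0}}=0$. This vanishing implies that Frobenius
is surjective on $\cO_L/\ell$ \cite[Thm.~6.6.12]{GR}.
\end{proof}

\subsection{Residue fields of the tower}

\begin{lemma}\label{lem:period}
Let $L/C$ be complete, let $x\in\cX(L)$, and suppose that
$x^*\EE\to\Ql$ splits as a map of $G_L$-modules. Then $x$ lifts to a
point $q\in P(L)$ such that $\vartheta(\partial q)=0$ whenever
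$\partial$ is the composite of $\delta$ with an $L$-linear form.
\end{lemma}

\begin{proof}
Choose a connected affinoid neighborhood $W$ of $x$ in the adic space
of $\cX_F$, with toric coordinates $T_1,T_2$. We take it inside a
Zariski open set on which $\cE$ has been trivialized. Let
$\widetilde W$ be its universal pro-finite \'etale cover, which is
affinoid perfectoid, and lift $x$ to
$\tilde x\in\widetilde W(C_L)$. Then $G_L$ acts on $\widetilde W$, and
evaluation at $\tilde x$ is equivariant. By
\cite[Prop.~6.10]{ScholzeHodge}, over $\widetilde W$ we have
\[
 \OB^+=\mathbb B_\dR^+[[X_1,X_2]],\qquad X_j=T_j-[T_j^\flat],
\]
and $\partial/\partial T_j$ acts as $\partial/\partial X_j$. For a
section $w$, let $\bar w\in C_L$ be the value at $\tilde x$ of its
reduction modulo $\Fil^1$.

Suppose that $w$ is fixed by $G_L$, and write
$w\equiv w_0+w_1X_1+w_2X_2$ modulo $\Fil^2$, with
$w_j\in\mathbb B_\dR^+$. We have
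$\sigma X_j=X_j-(\sigma-1)[T_j^\flat]$. Comparing coefficients in
$\sigma w=w$ shows that $\bar w,\bar w_1,\bar w_2\in L$ and that
$(\sigma-1)w_0\equiv\sum_jw_j(\sigma-1)[T_j^\flat]$ modulo $\Fil^2$.
Hence
\begin{equation}\label{eq:chain}
 \delta(\bar w)=\sum_j\overline{\partial w/\partial T_j}\;
 \delta(\bar T_j).
\end{equation}

The splitting gives a $G_L$-invariant section of $\EE$ over
$\widetilde W$ lifting $1$. Under the comparison isomorphism it
becomes an invariant horizontal section $u$ of
\[
 \Fil^0(\cE\otimes\OB)
 =\Fil^0\cE\otimes\Fil^0\OB+\cE\otimes\Fil^1\OB.
\]
The module $\cE\otimes\OB^+$ has a horizontal basis, obtained by
solving the connection in power series. The horizontal sections of
$\Fil^0\OB$ are $\mathbb B_\dR^+$ \cite[Cor.~6.13]{ScholzeHodge}.
Thus $u\in\cE\otimes\OB^+$. Its value $\bar u$ lies in
$x^*\Fil^0\cE$ and lifts $1$, so it defines $q\in P(L)$.

Write $\nabla=d+\sum A_j\,dT_j$, so that
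$\partial u/\partial T_j=-A_ju$. Applying \eqref{eq:chain} to the
coordinates of $u$ gives
\[
 \partial\bar u+\sum_j\partial(\bar T_j)\,\bar A_j\bar u=0.
\]
Applying \eqref{eq:chain} to algebraic functions shows that
$\sum_j\partial(\bar T_j)\bar A_j$ is the value of the algebraic
connection matrix on $\partial x$. The displayed equation therefore
says that $\vartheta(\partial q)=0$.
\end{proof}

\begin{proposition}\label{prop:perfectoid}
Let $\tilde x$ be a point of the scheme $\widetilde\cX_C$ whose image
$x\in\cX_F$ lies outside $\cZ$. For every valuation of its residue
field, the completion $L$ is perfectoid.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:de-rham}, Lemma~\ref{lem:period} applies and gives
$q\in P(L)$. If $\delta$ were nonzero on the residue field $F(x)$, we
could choose $\partial$ to be nonzero on $F(x)$. Then $q$ would be
horizontal, contrary to Proposition~\ref{prop:horizontal}. So $\delta$
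kills $F(x)$. The residue field of $\tilde x$ is algebraic over the
compositum of $C$ and $F(x)$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Universal norms}
\label{sec:norms}

We first show that universal norms vanish away from $\cZ$, and then
identify those supported on it.

\subsection{Vanishing on the complement}

Let $U\subseteq\cX_C\setminus\cZ_C$ be a nonempty Zariski open set, and
let $\pi_i:U_i\to U$ be its inverse image in $\cX_{i,C}$. Choose a
projective compactification $Y$ of $\cX$ over $k_0$. Write $|Y|$ for
the topological space underlying the adic space of $Y_C$, and $j$ for
the inclusion of $U$. Put
\[
 \cG_i=j_!\pi_{i*}\cO^+\ \text{ on }|Y|,\qquad
 \cF_{i,n}=j_!\pi_{i*}(\cO^+/\ell^n)\ \text{ on the adic \'etale site}.
\]
There are natural maps
\begin{equation}\label{eq:comparison}
 H^q(|Y|,\cG_i/\ell^n)\longrightarrow H^q_\et(Y_C,\cF_{i,n})
 \longleftarrow H^q_c(U_i,\Z/\ell^n)\otimes\cO_C.
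\end{equation}
The word \emph{almost} refers to the maximal ideal $\mathfrak m$ of
$\cO_C$. We use the following results.
\begin{enumerate}[label=(\alph*)]
\item
For a Zariski-constructible $\Z/\ell^n$-sheaf $\mathbb L$ on a proper
$C$-scheme, the map
$H^q(\mathbb L)\otimes\cO_C\to H^q(\mathbb L\otimes\cO^+)$ is an almost
isomorphism (\cite[Thm.~3.13]{ScholzeSurvey} and d\'evissage). This
applies to the right arrow of \eqref{eq:comparison}.
\item
For an affinoid perfectoid space $\Spa(A,A^+)$, the map
$A^+/\ell^n\to R\Gamma_\et(\Spa(A,A^+),\cO^+/\ell^n)$ is an almost
isomorphism \cite[Prop.~7.13]{ScholzePerfectoid}.
\item
The space $|Y|$ has cohomological dimension at most $\dim Y=2$
\cite[Prop.~2.5.8]{dJvdP}.
\end{enumerate}

\begin{lemma}\label{lem:almost}
The left arrow of \eqref{eq:comparison} becomes an almost isomorphism
in the direct limit over $i$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the projection from the \'etale site to $|Y|$. It
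suffices to show that
$\varinjlim\cG_i/\ell^n\to\varinjlim R\lambda_*\cF_{i,n}$ is an almost
isomorphism on stalks. We use the continuity of \'etale cohomology in
inverse limits \cite[Sec.~2.4]{Huber},
\cite[Thm.~7.17]{ScholzePerfectoid}.

If $y$ lies outside $U$, so do its generizations, and both stalks
vanish. Let $y\in U$ have completed residue pair $(L,L^+)$. The pullback
of $U_i$ to $\Spa(L,L^+)$ is a finite disjoint union of spaces
$\Spa(L_i,L_i^+)$, where $L_i/L$ is a finite field extension and $L_i^+$
is the integral closure of $L^+$. At level $i$, the map on stalks is the
product of the maps
\[
 L_i^+/\ell^n\longrightarrow
 R\Gamma_\et(\Spa(L_i,L_i^+),\cO^+/\ell^n).
\]
Consider a compatible system of components. The residue field of the
corresponding point of the scheme $\widetilde\cX_C$ is dense in
$\bigcup L_i$. So the completion of $\bigcup L_i$ is perfectoid, by
Proposition~\ref{prop:perfectoid}. By (b), the limit of the displayed
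maps along this system is an almost isomorphism.

Now let $\xi$ be a cohomology class of the cone at some level, and let
$\epsilon\in\mathfrak m$. The components at higher levels on which
$\epsilon\xi$ is nonzero form an inverse system of finite sets with empty
limit. One of these sets is empty, so $\epsilon\xi$ dies.
\end{proof}

\begin{proposition}\label{prop:vanishing}
With inverse limits taken along norm maps, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item
$\varprojlim_iH^1(U_i,\Zl(1))=0$.
\item
If $(c_i)\in\varprojlim_iH^2(\cX_{i,C},\Zl(1))^{G_{k_0}}$, then
$c_i|_{U_i}=0$ for every $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (a), (c) and Lemma~\ref{lem:almost}, the module
$\varinjlim H^3_c(U_i,\Z/\ell^n)\otimes\cO_C$ is almost zero. Hence
$\varinjlim H^3_c(U_i,\Z/\ell^n)=0$. Poincar\'e duality gives
$\varprojlim H^1(U_i,\Z/\ell^n(1))=0$ for all $n$, which proves (i).

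For (ii), cup product with $c_i$ defines linear forms
\[
 \phi_i:H^2_c(U_i,A)\longrightarrow A(-1)
 \qquad(A=\Zl\text{ or }\Z/\ell^n).
\]
They are compatible with pullback in the tower. By Poincar\'e duality it
suffices to show that they vanish for $A=\Z/\ell^n$.

Choose a smooth projective compactification $Y_i$ of $\cX_i$ over $k_0$
that maps to $Y$. The inverse image of $U$ in $Y_{i,C}$ is $U_i$, so we
have a commutative diagram
\[
\begin{tikzcd}[column sep=small]
H^2(|Y|,\cG_i) \arrow[r] \arrow[d] &
\varprojlim_rH^2_\et(Y_C,\cF_{i,r}) \arrow[d] &
H^2_c(U_i,\Zl)\otimes\cO_C \arrow[l] \arrow[d] \\
H^2(|Y_i|,\cO^+) \arrow[r] &
\varprojlim_rH^2_\et(Y_{i,C},\cO^+/\ell^r) &
H^2(Y_{i,C},\Zl)\otimes\cO_C. \arrow[l]
\end{tikzcd}
\]
The arrows pointing left are almost isomorphisms by (a). After inverting
$\ell$, the bottom row gives a $G_F$-equivariant map
\[
 \eta:H^2(Y_{i,F},\cO)\otimes_FC\longrightarrow
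 H^2(Y_{i,C},\Ql)\otimes C.
\]
Call $\beta\in H^2_c(U_i,\Zl)\otimes\cO_C$ \emph{coherent} if its image in
the middle of the top row comes from $H^2(|Y|,\cG_i)$.

We claim that $\phi_i$ kills coherent classes. After inverting $\ell$, it
factors through the $G_{k_0}$-equivariant form
$H^2_c(\cX_{i,C},\Ql)\to\Ql(-1)$ defined by $c_i$. Let $I$ be the image of
$H^2_c(\cX_{i,C},\Ql)$ in $H^2(Y_{i,C},\Ql)$. The kernel of the map to $I$
is a quotient of $H^1$ of the proper boundary, so it has weights at most
one. As $\Ql(-1)$ has weight two, the form factors through $I$. A coherent
class maps into $(I\otimes C)\cap\operatorname{im}\eta$. This semilinear
representation of $G_F$ is a subquotient of a sum of copies of $C$, so it
is spanned by invariants. Since $C(-1)^{G_F}=0$ \cite{Tate}, the form
vanishes on it. This proves the claim.

Let $\alpha\in H^2_c(U_i,\Z/\ell^n)$ and $\epsilon\in\mathfrak m$. By
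Lemma~\ref{lem:almost}, after increasing $i$ the image of $\epsilon\alpha$
in $H^2_\et(Y_C,\cF_{i,n})$ comes from $H^2(|Y|,\cG_i/\ell^n)$. By (c) it
then comes from some $\gamma\in H^2(|Y|,\cG_i)$. By (a), $\epsilon\gamma$
has the same image as a coherent class $\beta$. Now $\beta$ and
$\epsilon^2\alpha$ have the same image in $H^2_\et(Y_C,\cF_{i,n})$, so
$\epsilon\beta\equiv\epsilon^3\alpha$ modulo $\ell^n$. The claim gives
$\epsilon^3\phi_i(\alpha)=0$ in $(\cO_C/\ell^n)(-1)$. Since $\epsilon$ is
arbitrary, $\phi_i(\alpha)=0$.
\end{proof}

\subsection{Computation of the universal norms}

\begin{theorem}\label{thm:norms}
Let $X/K$ be non-isotrivial, and let $s$ be a section with kernel $N_m$,
where $m\geq1$. Then the map \eqref{eq:class-map} is an isomorphism
\[
 \Zl[\Sigma(s)]^{G_K}\xrightarrow{\ \sim\ }\sH_\infty(s).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the geometric statement.}
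Let $\mathcal D$ be the group of pushforward-compatible systems $(D_i)$ of
$\Zl$-divisors on the curves $X_{i,C(S)}$ whose supports all lie over one
finite set of closed points of $X_{C(S)}$. Any such finite set lies in the
generic fiber of a divisor $Z\subset\cX_{S'}$ that is finite \'etale over a
dense open $S'\subseteq S_C$ and contains $\cZ_{S'}$. Take
$U=\cX_{S'}\setminus Z$, and let $Z_i$ be the inverse image of $Z$. The
Gysin sequences
\[
 H^1(U_i,\Zl(1))\to H^0(Z_i,\Zl)\to
 H^2(\cX_{i,S'},\Zl(1))\to H^2(U_i,\Zl(1))
\]
consist of compact groups, so they remain exact in the limit. Since $S'$
has cohomological dimension one, the third term is $\sH(\cX_{i,S'}/S')$.
Proposition~\ref{prop:vanishing} and Lemma~\ref{lem:descent} now show that
\begin{equation}\label{eq:geometric-class}
 \cl:\mathcal D\longrightarrow\varprojlim_i\sH\bigl(X_{i,C(S)}/C(S)\bigr)
\end{equation}
is injective, and that its image contains the image of $\sH_\infty(s)$.
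In particular, \eqref{eq:class-map} is injective.

\emph{Step 2: descent of the divisor.}
Let $c\in\sH_\infty(s)$, and let $D=(D_i)\in\mathcal D$ have the same class
over $C(S)$. The map \eqref{eq:geometric-class} is equivariant for the group
$\Aut(C/k_0)$ of all field automorphisms, and this group fixes the image of
$c$. By injectivity it fixes $D$. Its fixed field is $k_0$, so each $D_i$ is
a $\Zl$-divisor on $X_i$ defined over $K$.

\emph{Step 3: descent of the equality.}
Put $B_i=H^0(S_C,T_\ell J_i)$. This is a quotient of
$H^1(\cX_{i,S'},\Zl(1))$, which injects into $H^1(U_i,\Zl(1))$. By
Proposition~\ref{prop:vanishing}(i) and compactness,
$\varprojlim B_i=0$. Hence, for given $i$ and $n$, the map
$B_{i'}\to B_i/\ell^n$ is zero for large $i'$. It follows that
$\varprojlim H^1(k_0,B_i)=0$. By \eqref{eq:degree} and
inflation--restriction, $H^1(k_0,B_i)$ is the kernel of
$\sH(\cX_i/S)\to\sH(\cX_{i,C}/S_C)$. Therefore $c=\cl(D)$ in
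$\sH_\infty(s)$.

\emph{Step 4: the support.}
The $D_i$ are supported over a finite $G_K$-stable subset of $X(\bar K)$.
Let $\Theta\subset\widetilde X(\bar K)$ be its inverse image. Then $D$ is a
$G_K$-invariant $\Zl$-valued measure on the profinite set $\Theta$. By
Lemma~\ref{lem:finite-orbits}, the set $\Theta_0$ of points with finite
orbit is finite. We must show that $D(O)=0$ for every compact open
$O\subseteq\Theta\setminus\Theta_0$.

The action \eqref{eq:fiber-action} factors through $N_m\rtimes\Aut(N_m)$.
This group is virtually pro-$\ell$, because $N_m$ is a finitely generated
pro-$\ell$ group. So some open $G'\subseteq G_K$ preserves $O$ and acts on it
through a pro-$\ell$ group. All its orbits in $O$ are infinite. Fix $n$.
By compactness, for large $i$ the set $O$ is the inverse image of a finite
subset of $X_i(\bar K)$ in which every $G'$-orbit has at least $\ell^n$
elements. The sizes of these orbits are powers of $\ell$, and $D_i$ is
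constant on each of them. Hence $\ell^n$ divides $D(O)$ for every $n$.
Thus $D$ is supported on $\Theta_0$, and comes from
$\Zl[\Sigma(s)]^{G_K}$.
\end{proof}

\section{Proofs of the main theorems and consequences}
\label{sec:main}

Throughout, $K/\Q$ is finitely generated, $X/K$ is non-isotrivial of genus
$g\geq2$, and $\ell$ is any prime. By Lemma~\ref{lem:finite-orbits} and
Theorem~\ref{thm:norms}, for $m\geq1$ we have
\begin{equation}\label{eq:recursion}
 \Sec_K(N_{m+1})=\coprod_{[s]\in\Sec_K(N_m)}
 \bigl\{D\in\Zl[\Sigma(s)]^{G_K}:\deg D=1\bigr\}.
\end{equation}
The section of a point $y\in X(K)$ corresponds to $D=[y]$.

\subsection{Metabelian sections}

\begin{theorem}\label{thm:metabelian}
The assignment $([s],D)\mapsto D$ identifies $\Sec_K(N_2)$ with the set of
$G_K$-invariant $\Zl$-divisors of degree one on $X_{\bar K}$ that are
supported on a single $\ell'$-packet.
\end{theorem}

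\begin{proof}
Let $K'/K$ be finite, and let $y,y'\in X(K')$. The equality
$\cl(y)=\cl(y')$ holds in $\sH(X_{K'}/K')$ exactly when $y-y'$ is
infinitely $\ell$-divisible in $J(K')$. This group is finitely generated, so
the condition says that $y$ and $y'$ lie in the same $\ell'$-packet. Thus,
for a section $s$ with kernel $N_1$, the set $\Sigma(s)$ is contained in one
packet, and the assignment lands in the stated set.

It is injective: the component at $X_0=X$ of the universal norm $\cl(D)$
is the class of $s$, so $D$ determines $[s]$.

Conversely, let $D$ be a divisor as in the statement, and let $s$ correspond
to $\cl(D)\in\sH(X/K)$ under Lemma~\ref{lem:abelian}. Over a field on which
all points of the support are rational, they have a common class, and this
class equals $\cl(D)$. Hence the support lies in $\Sigma(s)$, and $([s],D)$
occurs in \eqref{eq:recursion}.
\end{proof}

\subsection{Solvable and full profinite sections}

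\begin{theorem}\label{thm:solvable}
For every $m\geq3$, the map $X(K)\to\Sec_K(N_m)$ is bijective.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:metabelian}, the map $X(K')\to\Sec_{K'}(N_2)$ is
injective for every finite $K'/K$. This gives injectivity. It also shows
that $\Sigma(s)$ has at most one element when $s$ has kernel $N_{m-1}$,
since $m-1\geq2$. An invariant divisor of degree one on such a set is $[y]$
for some $y\in X(K)$. Surjectivity now follows from \eqref{eq:recursion}.
\end{proof}

\begin{corollary}\label{cor:profinite}
The maps $X(K)\to\Sec_K(\Delta)\to\Sec_K(N)$ are bijective.
\end{corollary}

\begin{proof}
The composite is bijective by Theorem~\ref{thm:solvable} and
Lemma~\ref{lem:limit}. It remains to show that every section $s$ with kernel
$\Delta$ comes from a point, for which we use Tamagawa's argument
\cite{Tamagawa}. Form the tower $(X_i)$ of $s$ from a cofinal sequence of
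open characteristic subgroups of $\Delta$. Each $X_i$ is non-isotrivial by
Lemma~\ref{lem:dominated}, and $s$ induces a geometrically pro-$\ell$
section for $X_i$. Hence $X_i(K)$ is nonempty. It is finite by Faltings's
theorem for finitely generated fields. So $\varprojlim X_i(K)$ is nonempty,
and the image in $X(K)$ of any of its elements induces $[s]$.
\end{proof}

\subsection{The generic pointed curve}

\begin{corollary}\label{cor:generic}
If the field of moduli of $X$ has transcendence degree at least $2g$ over
$\Q$, then $X(K)\to\Sec_K(N_2)$ is bijective. Moreover, part \textup{(iii)}
of the main theorem holds, and it holds also for the kernels $N$ and
$\Delta$.
\end{corollary}

\begin{proof}
Suppose that $y\neq y'$ and that $y-y'$ is torsion. Then there is a map
$X_{\bar K}\to\mathbb P^1$ totally ramified over $0$ and $\infty$. By the
Riemann--Hurwitz formula it has between one and $2g$ further branch points,
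and we may scale one of them to $1$. The curve is defined over the algebraic
closure of the field generated by the others. So its field of moduli has
transcendence degree at most $2g-1$. Under our hypothesis every packet is
therefore a single point, and Theorem~\ref{thm:metabelian} gives the first
assertion.

For the generic pointed curve the transcendence degree is $3g-3$, which is at
least $2g$ when $g\geq3$. Its rational points are the $n$ markings
\cite[Thm.~1]{Hain}. With Theorem~\ref{thm:solvable} and
Corollary~\ref{cor:profinite}, this gives the classification over
$K=k(\M_{g,n/k})$ for all the kernels in question. Since
$G_K\to\pi_1(\M_{g,n/k})$ is surjective, section classes over the stack inject
into those over $K$. The tautological classes exist over the stack, so the
two sets agree.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
For $g\geq2$, consider the genus-$g$ curves over $K=\Q(t)$ given by
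\[
 y^2=(x-t)\prod_{j=1}^{2g}(x-j),\qquad\qquad
 y^2=x^{2g+1}+(1+tx)^2.
\]
Each family has an irreducible fiber with a single node, so both curves are
non-isotrivial. The first has distinct rational Weierstrass points, whose
difference has order two. On the second, the divisor of $y-1-tx$ is
$(2g+1)\bigl([(0,1)]-[\infty]\bigr)$. Thus, for every $\ell$, one of the two
curves has distinct rational points $p,p'$ in the same $\ell'$-packet. The
divisors $\lambda[p]+(1-\lambda)[p']$ with $\lambda\in\Zl$ give uncountably
many classes in $\Sec_K(N_2)$. So Theorem~\ref{thm:solvable} fails for $m=2$.

On the generic pointed curve with $n\geq1$, the first marking $x_1$ is a
generic point of the unpointed curve. Hence $(2g-2)x_1-\omega_X$ has infinite
order in $J(K)$. The set $\Sec_K(N_1)$ is a torsor under $H^1(K,T_\ell J)$,
and is therefore infinite. So part (iii) of the main theorem fails for $m=1$.
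\end{remark}

\end{document}
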